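\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{cor}[df]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[df]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\srk}{srk}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\AR}{AR}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\length}{length}
\newcommand\OO{\mathcal{O}}
\newcommand\EE{\mathbb{E}}
\newcommand\VV{\mathcal{V}}
\newcommand\RR{\mathcal{R}}
\newcommand\BB{\mathcal{B}}
\newcommand\FF{\mathcal{F}}

\begin{document}

\title{Almost linear bounds in Artin's problem for systems of $p$-adic cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
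\maketitle

\begin{abstract}
We prove that $r$ cubic forms over a $p$-adic field, $p$ odd, have a common nontrivial zero once the number of variables exceeds $Cr(\log 2r)^4$, where $C$ is an absolute constant. Artin's conjecture predicts the threshold $9r$, while Schmidt's bound from 1982 is of order $r^3$. The proof minimizes the system over integral models in which quadratic forms, as well as linear forms, may be divided by the uniformizer.

The main ingredient is a criterion for a system of quadrics and cubics over a fixed finite field to have nonsingular zeros. It applies even when the ranks of the forms are much smaller than their number. We also obtain an analogue of Warning's second theorem modulo odd prime powers, and bounds for linear spaces on intersections of cubics.
\end{abstract}

\section{Introduction}

Let $K$ be a finite extension of $\mathbb{Q}_p$, with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\mathbb{F}_q$. Brauer \cite{Bra45} showed that forms of degrees $d_1,\ldots,d_r$ over $K$ in sufficiently many variables have a common nontrivial zero. Artin conjectured that more than $d_1^2+\ldots+d_r^2$ variables are enough. The conjecture holds for one cubic form \cite{Dem50,Lew52}, and over $\mathbb{Q}_p$ when $p$ is large in terms of $r$ and the degrees \cite{AK65}. It fails in degree four \cite{Ter66}.

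Let $v_K(r)$ be the largest number of variables in a system of $r$ cubic forms over $K$ having only the trivial zero. Reduced norms of a division algebra of degree $3$, taken in disjoint sets of variables, show that $v_K(r)\geq 9r$, and Artin's conjecture predicts equality. For a fixed field, the known upper bounds are far from this. Diagonalization gives bounds of order $r^4$ \cite{LS83,Woo98}, and Schmidt \cite{Sch82} proved by exponential sums that $v_{\mathbb{Q}_p}(r)=O(r^3)$. We know of no published improvement of this exponent. Two questions arise. How fast does $v_K(r)$ grow? And how many solutions must $r$ cubic congruences have modulo a high power of $\varpi$?

\paragraph*{Zeros of systems of cubic forms}

Our main result answers the first question, for odd $p$, up to a logarithmic factor. Logarithms are in base $2$ unless indicated otherwise.

\begin{thm}\label{Thm/Zeros}
There is an absolute constant $C$ with the following property. If $p$ is odd, then any $r\geq1$ forms of degrees $1$, $2$ or $3$ over $K$ in more than $Cr(\log 2r)^4$ variables have a common nontrivial zero over $K$. In particular,
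\[
9r\leq v_K(r)\leq Cr(\log 2r)^4 .
\]
\end{thm}

Thus the exponent of growth of $v_K(r)$ is $1$, as Artin's conjecture predicts. We do not prove the conjecture itself, and we do not treat $p=2$ (see Remark \ref{Rmk/Two}). Bounds of order $r\log r$ were known for diagonal forms, by work of Low, Pitman and Wolff \cite{LPW88}. Since the theorem allows quadratic equations, it also produces linear spaces.

\begin{cor}\label{Cor/Linear}
If $p$ is odd, any $r$ cubic forms over $K$ in $n$ variables vanish on a common $m$-dimensional subspace of $K^n$, provided that
\[
n\geq m+r\binom{m}{2}+Crm(\log 2rm)^4 .
\]
\end{cor}

For a general system, such a subspace can exist over $\overline{K}$ only if $m(n-m)\geq r\binom{m+2}{3}$. So the corollary has the correct order of magnitude when $m\geq(\log 2r)^4$.

\paragraph*{Counts of solutions and integral models}

Warning's second theorem \cite{War35} says that a proportion at least $q^{-3r}$ of $\mathbb{F}_q^n$ satisfies $r$ given homogeneous cubic equations. We deduce Theorem \ref{Thm/Zeros} from an analogue modulo every power of $\varpi$.

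\begin{thm}\label{Thm/Count}
There is an absolute constant $C'$ with the following property. Let $p$ be odd and let $F_1,\ldots,F_r\in\OO[x_1,\ldots,x_n]$ be forms of degrees $1$, $2$ or $3$. Then for all $\nu\geq1$,
\[
\sharp\{x\in(\OO/\varpi^\nu)^n\ \vert\ F_1(x)=\ldots=F_r(x)=0\}\ \geq\ q^{\nu\left(n-C'r(\log 2r)^4\right)}.
\]
\end{thm}

A classical approach to such problems is to choose a minimal integral model, find a nonsingular zero of its reduction, and apply Hensel's lemma; see Birch, Lewis and Murphy \cite{BLM62} and Heath-Brown \cite{HB10}. The minimization is usually over linear changes of variables. For cubic systems, the condition which this imposes on the reduction does not ensure a nonsingular zero (Remark \ref{Rmk/Skew}). We therefore allow quadratic forms to be divided by $\varpi$ too, and keep the quotients as new variables of degree $2$. Trading forms for auxiliary forms of lower degree is familiar from regularization arguments, as in \cite{AH20,LZ24}. Here we also let the auxiliary conditions be relaxed, and this bounds their number independently of $\nu$.

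The reduction of a minimal model consists of quadrics and cubics. It has the property that $w$ independent equations cannot be absorbed by fewer than $\kappa w$ additional forms of lower degree, where $\kappa$ is of order $(\log 2r)^2$. Theorem \ref{Thm/Finite} shows that this forces nonsingular zeros over every finite field of odd order. The difficulty is that a single cubic may have rank as small as $\kappa$, while there may be about $\kappa r$ quadrics. We work with the rank of a cubic modulo the quadrics, a case of the relative rank of Lampert and Ziegler \cite{LZ24}, and show that few combinations of the cubics have small relative rank.

This counting statement is reminiscent of the reverse Minkowski theorem \cite{RS24}. Its proof borrows the idea of fingerprints and containers from combinatorics \cite{KW82,BMS15,ST15}. The containers are built by comparing the slice decompositions of three cubics with sum zero. Related comparisons of decompositions appear in work of Kazhdan and Polishchuk \cite{KP23} and of Karam \cite{Kar23}. We rule out a large singular locus by counting first-order jets, in the spirit of \cite{Mus01,AA18}. Beyond standard facts, the only result that we use without proof is the linear comparison between the slice and analytic ranks of trilinear forms \cite{CM22}.

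Section \ref{Sect/Prelim} introduces the notions of rank and stability that we need, together with a general counting lemma. Section \ref{Sect/Finite} proves the theorem over finite fields. In Section \ref{Sect/Padic} we construct minimal models and prove the three statements above.

\section{Preliminaries}\label{Sect/Prelim}

\subsection{Ranks and exponential sums}

In Sections \ref{Sect/Prelim} and \ref{Sect/Finite}, $k=\mathbb{F}_q$ has odd characteristic $p$ and $\psi$ is a nontrivial additive character of $k$. We work in graded rings
\[
S=k[x_1,\ldots,x_n,h_1,\ldots,h_{n'}],\qquad \deg x_i=1,\quad \deg h_i=2 .
\]
Elements of $S_1$, $S_2$, $S_3$ are called linear forms, quadrics and cubics. Unless another range is given, $\EE$ denotes the average over $(x,h)\in k^{n+n'}$. If $E\subseteq S_1$ is a subspace, then $S/(E)$ is a ring of the same kind, and
\begin{equation}\label{Eq/Gr}
(E)^j/(E)^{j+1}\simeq\Sym^jE\otimes S/(E).
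\end{equation}
Put $Z=0$ if $p>3$, and $Z=\{\ell^3\ \vert\ \ell\in S_1\}$ if $p=3$. This is the vector space of cubics whose partial derivatives all vanish.

The rank $\rk R$ of a quadric $R$ is its usual rank if $R\in k[x]$, and is infinite if $R$ involves some $h_i$. A quadric of finite rank lies in the ideal generated by its partial derivatives, which span a space of dimension $\rk R$. If $R$ has rank $\rho$ in $S/(E)$, the standard bound for Gauss sums gives
\begin{equation}\label{Eq/Gauss}
\left\vert\EE_{(x,h)\in U}\,\psi(R(x,h))\right\vert\leq q^{-\rho/2}
\end{equation}
for every translate $U$ of the zero set of $E$. The average is zero when $\rho=\infty$.

\begin{df}
Let $J$ be a homogeneous ideal and $P$ a cubic. The slice rank $\srk_JP$ is the least dimension of a subspace $A\subseteq S_1$ such that $P\in J+(A)$. We write $\srk P$ when $J=0$.
\end{df}

For a trilinear form $T$ on a vector space $U$, let $\SR(T)$ be the least sum of the codimensions of three subspaces $U_1,U_2,U_3$ such that $T$ vanishes on $U_1\times U_2\times U_3$. Define $\AR(T)$ by requiring that $T(u,v,\cdot)=0$ for a proportion $q^{-\AR(T)}$ of the pairs $(u,v)$. The following is a theorem of Cohen and Moshkovitz. A bound of the same shape was found independently by Adiprasito, Kazhdan and Ziegler \cite{AKZ21}.

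\begin{thm}[\cite{CM22}]\label{Thm/CM}
Over any finite field other than $\mathbb{F}_2$, every trilinear form satisfies $\SR(T)\leq9\AR(T)$.
\end{thm}

\begin{cor}\label{Cor/Abs}
Let $P$ be a cubic with $\srk P\geq\sigma\geq10$, and let $R\in k[x]_2$. Then $\vert\EE\,\psi(P+R)\vert\leq q^{-\sigma/40}$.
\end{cor}

\begin{proof}
Write $P=P_0(x)+\sum_ih_i\ell_i(x)$. Let $U\subseteq k^n$ be the zero set of the $\ell_i$ and $t$ its codimension. Averaging over $h$ gives $\EE\,\psi(P+R)=q^{-t}\,\EE_{x\in U}\,\psi(P_0+R)$. Let $T$ be the trilinear form given by the third differences of $P_0\vert_U$. Differencing twice, we get $\vert\EE_{x\in U}\,\psi(P_0+R)\vert^4\leq q^{-\AR(T)}$.

The form $T$ vanishes identically on a subspace of $U$ of codimension at most $\SR(T)$. On this subspace $P_0$ is zero or the cube of a linear form. Hence $\sigma\leq t+\SR(T)+1$, and Theorem \ref{Thm/CM} gives $t+\AR(T)/4\geq(\sigma-1)/36\geq\sigma/40$.
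\end{proof}

\subsection{Stable families of quadrics}

A family of quadrics is a linear map $\VV\rightarrow S_2$, $\beta\mapsto R_\beta$, with $\VV$ of finite dimension. Given such a family and a subspace $E\subseteq S_1$, we put $W(E)=\{\beta\in\VV\ \vert\ R_\beta\in(E)\}$.

\begin{df}
The family is $\kappa$-stable if $\dim W(E)\leq\dim E/\kappa$ for every $E$. A subspace of $S_2$ is $\kappa$-stable if its inclusion is.
\end{df}

In a $\kappa$-stable family, $\rk R_\beta\geq\kappa$ for all $\beta\neq0$. Any family can be made stable by imposing linear conditions:

\begin{lem}\label{Lem/Closure}
For every family, every $E\subseteq S_1$ and every $\kappa>0$, there is a subspace $E'\supseteq E$ of $S_1$ such that
\[
\dim E'\leq\dim E+\kappa\dim W(E')
\]
and the induced family $\VV/W(E')\rightarrow(S/(E'))_2$ is $\kappa$-stable.
\end{lem}

\begin{proof}
Choose $E'\supseteq E$ minimizing $\dim E'-\kappa\dim W(E')$. Comparison with $E$ gives the inequality, and comparison with the subspaces containing $E'$ gives stability.
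\end{proof}

The next lemma says that, in degree $3$, a stable space of quadrics is independent of any space of linear forms up to a small error.

\begin{lem}\label{Lem/Syz}
Let $\RR\subseteq S_2$ be $\kappa$-stable, with $\kappa\geq4$. Let $N\subseteq E\subseteq S_1$ be subspaces and let $G\in S_1\RR$.
\begin{enumerate}
\item If $G\in(E)$, then $G\in(N')+E'\RR$ for some subspaces $N'$ and $E'\supseteq E$ of $S_1$ with $\dim N'\leq2\dim E/\kappa$ and $\dim E'\leq2\dim E$.
\item If $G\in(N)+(E)^2$, then $G\in(N')$ for some subspace $N'\supseteq N$ of $S_1$ with $\dim N'\leq\dim N+3\dim E/\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
First note that a $2$-stable space of quadrics has no linear syzygy. Indeed, a nonzero syzygy can be written $\sum_{i=1}^t\ell_iR_i=0$, where $t\geq1$ and both the $\ell_i$ and the $R_i$ are linearly independent. By \eqref{Eq/Gr}, all the $R_i$ then lie in $(\ell_1,\ldots,\ell_t)$, which contradicts $2$-stability.

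Apply Lemma \ref{Lem/Closure} to $\RR$ and $E$, with constant $2$. Let $W=\RR\cap(E')$ and $w=\dim W$. We have $w\leq\dim E'/\kappa$ and $\dim E'\leq\dim E+2w$. Hence $\dim E'\leq2\dim E$ and $w\leq2\dim E/\kappa$. Choose a complement $\RR'$ of $W$ in $\RR$. It embeds as a $2$-stable space in $\overline{S}=S/(E')$. Write
\[
G=\sum_{j=1}^w\mu_jW_j+\sum_i\ell_iR_i,
\]
where $(W_j)$ and $(R_i)$ are bases of $W$ and $\RR'$, and $\mu_j,\ell_i\in S_1$. In both cases $G\in(E')$, so $\sum_i\ell_iR_i=0$ in $\overline{S}$. Therefore all $\ell_i$ lie in $E'$. This proves 1, with $N'$ the span of the $\mu_j$.

For 2, consider the map given by \eqref{Eq/Gr}:
\[
(E')\longrightarrow E'\otimes\overline{S}\longrightarrow(E'/N)\otimes\overline{S}/(\mu_1,\ldots,\mu_w).
\]
It kills $G$ and every $\mu_jW_j$, so $\sum_i\ell_i\otimes R_i$ is zero in the target. The kernel of $\RR'\rightarrow\overline{S}/(\mu_1,\ldots,\mu_w)$ has dimension $w'\leq w/2$. We may choose the basis so that $R_1,\ldots,R_{w'}$ span this kernel. Then $\ell_i\in N$ for $i>w'$. Take for $N'$ the span of $N$, the $\mu_j$ and $\ell_1,\ldots,\ell_{w'}$.
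\end{proof}

We can now describe the systems that will arise as reductions of minimal models. Let $Q_1,\ldots,Q_m\in k[x]_2$ and $P_1,\ldots,P_s\in S_3$. We write $Q_\beta=\sum_i\beta_iQ_i$, $P_\alpha=\sum_j\alpha_jP_j$ and $I=(Q_1,\ldots,Q_m)$.

\begin{df}\label{Def/S}
The system $(Q,P)$ has property $(\mathrm{S}_\kappa)$ if:
\begin{enumerate}
\item the family $\beta\mapsto Q_\beta$ is $\kappa$-stable;
\item whenever an ideal $J$ is generated by $I$ and $t$ further elements of degrees $1$ or $2$, the space $\{\alpha\in k^s\ \vert\ P_\alpha\in J\}$ has dimension at most $t/\kappa$.
\end{enumerate}
\end{df}

In particular, property $(\mathrm{S}_\kappa)$ implies $\srk_IP_\alpha\geq\kappa$ for $\alpha\neq0$.

\subsection{Counts of elements of small rank}

A rank function on a $k$-vector space $\VV$ is a subadditive function $\Vert\cdot\Vert:\VV\rightarrow\mathbb{N}\cup\{\infty\}$ which is invariant under $k^\times$ and vanishes exactly at $0$.

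\begin{lem}\label{Lem/Count}
For every $B\geq1$ there is a constant $C(B)$ with the following property. Let $M\geq1$ and $\kappa\geq C(B)(\log 2M)^2$, and let $\Vert\cdot\Vert$ be a rank function on a space $\VV$ of dimension at most $M$. Suppose that, for every nonzero subspace $\VV'\subseteq\VV$ and every integer $\sigma\geq1$, there is a collection of subspaces of $\VV'$, called containers, such that:
\begin{enumerate}
\item there are at most $\vert\VV'\vert^{B\log 2\sigma}$ containers, each of dimension at most $B\sigma/\kappa$;
\item every subspace of $\VV'$ on which $\Vert\cdot\Vert\leq\sigma$ lies in a container.
\end{enumerate}
Then for every integer $\rho\geq0$, the set $\Gamma=\{\alpha\in\VV\ \vert\ \Vert\alpha\Vert\leq\rho\}$ has at most $q^{\rho/1000}$ elements.
\end{lem}

\begin{proof}
We may assume $\rho\geq1$. Let $D\geq1$ be a constant to be chosen, and set $C(B)=BD$, $L=\log 2M$ and $\theta=DL^2$. Containers then have dimension at most $\sigma/\theta$.

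Let $\VV'$ have dimension $v\geq2\rho/\theta$. Put $l=\lfloor\theta v/(2\rho)\rfloor\geq1$ and $\sigma=l\rho$, so that $v/l\leq4\rho/\theta$ and $2\sigma\leq\theta v$. Any $l$ elements of $\Gamma\cap\VV'$ span a subspace on which $\Vert\cdot\Vert\leq\sigma$. So every $l$-tuple from $\Gamma\cap\VV'$ lies in a container, and containers have dimension at most $v/2$. If $\VV''$ is a container with $\vert\Gamma\cap\VV''\vert$ maximal, counting tuples gives
\[
\vert\Gamma\cap\VV'\vert^l\leq q^{vB\log(\theta M)}\,\vert\Gamma\cap\VV''\vert^l .
\]
Hence $\vert\Gamma\cap\VV'\vert\leq q^{4B\rho\log(\theta M)/\theta}\,\vert\Gamma\cap\VV''\vert$.

Starting from $\VV$, at most $L$ such steps lead to a subspace of dimension less than $2\rho/\theta$. Since $\log(\theta M)\leq(3+\log D)L$, we obtain
\[
\log_q\vert\Gamma\vert\leq\frac{4B(3+\log D)+2}{D}\,\rho .
\]
This is at most $\rho/1000$ when $D$ is large in terms of $B$.
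\end{proof}

For quadrics, containers come from an argument with elements of maximal rank, of the kind introduced by Flanders \cite{Fla62}.

\begin{prop}\label{Prop/CountQuad}
There is an absolute constant $C_1$ such that, if $\dim\VV\leq M$ and the family $\VV\rightarrow S_2$ is $\kappa$-stable with $\kappa\geq C_1(\log 2M)^2$, then $\sharp\{\beta\in\VV\ \vert\ \rk R_\beta\leq\rho\}\leq q^{\rho/1000}$ for all $\rho\geq0$.
\end{prop}

\begin{proof}
Consider a linear space of quadratic forms on a vector space $V$, and let $R_0$ be a member of maximal rank. We claim that any member $R$ has rank at most $\frac12\rk R_0$ on the radical of $R_0$. Let $a$ be this rank. Choose an $a$-dimensional subspace $V_0$ of the radical on which $R$ is nondegenerate, and let $V_1$ be its orthogonal complement for $R$. The decomposition $V=V_0\oplus V_1$ is orthogonal for both $R$ and $R+R_0$. Therefore
\[
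2\rk R_0\geq\rk R+\rk(R+R_0)=2a+\rk R\vert_{V_1}+\rk(R+R_0)\vert_{V_1}\geq2a+\rk R_0,
\]
which proves the claim.

Now let $W\subseteq\VV'$ be a subspace on which $\rk R_\beta\leq\sigma$. Choose an element of $W$ of maximal rank, restrict to its radical, and repeat. The maximal rank is at least halved each time. After $\lfloor\log 2\sigma\rfloor$ steps we have $W\subseteq W(E)$, where $\dim E\leq2\sigma$ and $E$ is determined by the sequence of chosen elements. The spaces $W(E)\cap\VV'$ obtained in this way are containers with $B=2$, so Lemma \ref{Lem/Count} applies.
\end{proof}

\section{Nonsingular zeros of stable systems over finite fields}\label{Sect/Finite}

A common zero of $Q_1,\ldots,Q_m,P_1,\ldots,P_s$ is called nonsingular if the differentials of these $m+s$ polynomials are linearly independent there. The goal of this section is the following result.

\begin{thm}\label{Thm/Finite}
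There is an absolute constant $C_0$ with the following property. Suppose that $(Q,P)$ has property $(\mathrm{S}_\kappa)$, with $M\geq\max(1,m+s)$ and $\kappa\geq C_0(\log 2M)^2$. Then the proportion of points of $k^{n+n'}$ which are nonsingular zeros is at least $\frac12q^{-m-s}$.
\end{thm}

The proof rests on three statements. The first bounds the number of cubics of small relative rank.

\begin{prop}\label{Prop/CountCub}
There is an absolute constant $C_2$ such that, if $(Q,P)$ has property $(\mathrm{S}_\kappa)$ with $s\leq M$ and $\kappa\geq C_2(\log 2M)^2$, then $\sharp\{\alpha\in k^s\ \vert\ \srk_IP_\alpha\leq\rho\}\leq q^{\rho/1000}$ for all $\rho\geq0$.
\end{prop}

The second bounds an exponential sum on the intersection of the quadrics. The point is that $\sigma$ may be much smaller than $m$.

\begin{prop}\label{Prop/Sum}
There is an absolute constant $C_3$ with the following property. Suppose that $m\leq M$ and that $\beta\mapsto Q_\beta$ is $\kappa$-stable, with $\kappa\geq C_3(\log 2M)^2$. Then every cubic $P$ with $\sigma=\srk_IP\geq10$ satisfies
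\[
\Big\vert\sum_{\beta\in k^m}\EE\,\psi(P+Q_\beta)\Big\vert\leq2q^{-\sigma/50}.
\]
\end{prop}

The third concerns the equations of first-order jets. Let $\widetilde{S}=S[\dot x,\dot h]$, with $\deg\dot x_i=1$ and $\deg\dot h_i=2$. For $f\in S$, put $\dot f=\sum_i\dot x_i\,\partial f/\partial x_i+\sum_i\dot h_i\,\partial f/\partial h_i$. Let $\widetilde{I}$ be the ideal generated by the $Q_i$ and the $\dot Q_i$.

\begin{lem}\label{Lem/Jets}
Suppose that $\beta\mapsto Q_\beta$ is $\kappa$-stable, with $\kappa\geq3$. Then the family $(\beta,\beta')\mapsto Q_\beta+\dot Q_{\beta'}$ is $\kappa/2$-stable. Moreover, if $G,H\in S_3$ and $\srk_{\widetilde{I}}(G+\dot H)\leq\rho$, then $\srk_IG$ and $\srk_IH$ are at most $3\rho+1$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{Thm/Finite}]
Let $X\subseteq k^{n+n'}$ be the zero set of $(Q,P)$. By orthogonality of characters,
\[
q^{m+s}\,\EE\,\mathbf{1}_X=1+\sum_{\beta\neq0}\EE\,\psi(Q_\beta)+\sum_{\alpha\neq0}\sum_\beta\EE\,\psi(P_\alpha+Q_\beta).
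\]
The same formula holds for the jet system, formed by the quadrics $Q_i,\dot Q_i$ and the cubics $P_j,\dot P_j$. Take $C_0$ large. By Proposition \ref{Prop/CountCub} and Lemma \ref{Lem/Jets}, both systems have the following properties:
\begin{itemize}
\item there are at most $2M$ equations, and the quadrics form a $\kappa/2$-stable family;
\item every nontrivial combination of the cubics has relative slice rank at least $(\kappa-1)/3\geq\kappa/4$;
\item for $\rho\geq1$, at most $q^{2(3\rho+1)/1000}\leq q^{\rho/100}$ combinations have relative slice rank at most $\rho$.
\end{itemize}
We estimate the first sum by \eqref{Eq/Gauss} and Proposition \ref{Prop/CountQuad}, and the second by Proposition \ref{Prop/Sum}. For either system, their total has absolute value at most
\[
\sum_{\rho\geq\kappa/4}\left(q^{\rho/1000-\rho/2}+2q^{\rho/100-\rho/50}\right)\leq\frac{1}{10}.
\]

Let $m+s-\delta(z)$ be the rank of the Jacobian matrix at $z\in X$. A proportion $q^{\delta(z)-m-s}$ of the vectors $\dot z$ complete $z$ to a zero of the jet system. Hence
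\[
q^{m+s}\,\EE\,\mathbf{1}_X\geq\frac{9}{10},\qquad q^{m+s}\,\EE\left(\mathbf{1}_Xq^{\delta}\right)\leq\frac{11}{10}.
\]
At a singular zero we have $q^\delta-1\geq2$. So singular zeros have density at most $\frac{1}{10}q^{-m-s}$, and nonsingular zeros have density at least $\frac{8}{10}q^{-m-s}$.
\end{proof}

\subsection{Cubics of small relative rank}

To prove Proposition \ref{Prop/CountCub}, we construct containers for $\srk_I$. Set $c=10^6$. In this subsection, $J$ denotes an ideal generated in degrees $1$ and $2$. We let $\RR_J$ be the image of $J_2$ in $S/(J_1)$ and put
\[
\Phi(J)=\dim J_1+c\dim\RR_J .
\]
We call $J$ stable if $\RR_J$ is $c$-stable. Adjoining a linear form to $J$ raises $\Phi$ by at most $1$, and adjoining a quadric raises it by at most $c$. By Lemma \ref{Lem/Closure}, we can adjoin linear forms to any $J$ so as to obtain a stable ideal $J^{\mathrm{st}}$ with $\Phi(J^{\mathrm{st}})\leq\Phi(J)$. We fix one choice of $J^{\mathrm{st}}$ for each $J$.

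Suppose that three cubics have sum zero, and that their slices are almost pairwise independent. The next lemma shows that the first cubic then vanishes to higher order along a linear space, up to a small error.

\begin{lem}\label{Lem/Three}
Let $J$ be stable and $j\in\{1,2,3\}$. Let $t\geq1$ and $0\leq e\leq t$ be real numbers, with $e=0$ if $j=1$. For $i=1,2,3$, let $G_i\in(N_i)+(A_i)^j$ be a cubic, where $N_i,A_i\subseteq S_1$ satisfy $\dim N_i\leq e$ and $\dim A_i\leq t$. Assume that $G_1+G_2+G_3\in J+Z$.

Let $\Delta$ be the sum of the dimensions of the three pairwise intersections of the images of the $A_i$ in $S_1/J_1$. If $j=1$, let $\BB\subseteq S_2$ be a subspace such that $G_2\in A_2\BB$; otherwise let $\BB=0$. Then
\[
G_1\in J+(\BB)+Z+(N)+(E)^{j+1}
\]
for some $N,E\subseteq S_1$ with $\dim E\leq8t$ and $\dim N\leq12e+84t/c+\Delta$.
\end{lem}

\begin{proof}
Passing to $S/(J_1)$, we assume $J_1=0$. Write $G_1+G_2+G_3=G+\ell^3$, with $G\in S_1\RR_J$ and with $\ell=0$ unless $p=3$. Put
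\[
N_0=N_1+N_2+N_3,\qquad E_0=N_0+A_1+A_2+A_3+k\ell .
\]
If $j=1$, then $\dim E_0\leq4t$ and $G\in(E_0)$. Part 1 of Lemma \ref{Lem/Syz} gives $G\in(N')+E\RR_J$, with $E\supseteq E_0$, $\dim E\leq8t$ and $\dim N'\leq8t/c$. If $j\geq2$, take $E=E_0$, of dimension at most $7t$. Then $G\in(N_0)+(E)^2$, and part 2 of the lemma gives $G\in(N')$ for some $N'\supseteq N_0$. In all cases $\dim N'\leq3e+21t/c$.

Let $N$ be the preimage in $S_1$ of the sum of the pairwise intersections of the images of the $A_i$ in $S_1/N'$. Dividing by $N'$ raises the dimension of each intersection by at most $\dim N'$. Thus $\dim N\leq4\dim N'+\Delta$, as required.

Modulo $N$, the $A_i$ meet pairwise in $0$. To see this, work modulo $N'$ and suppose that $a_1-a_2=n_{12}+n_{13}+n_{23}$, with $a_i\in A_i$ and $n_{ii'}\in A_i\cap A_{i'}$. Then $a_1-n_{12}-n_{13}=a_2+n_{23}$ lies in $A_1\cap A_2$, so $a_1\in N$. From now on we work in $S/(N)$.

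Suppose that $j=1$. The map $(E)\rightarrow E\otimes S/(E,\RR_J,\BB)$ given by \eqref{Eq/Gr} kills $G$, $G_2$ and $\ell^3$. So the images of $G_1$ and $G_3$ are opposite. Their first tensor factors lie in $A_1$ and $A_3$ respectively, hence both images are zero. This gives $G_1\in(E)^2+(\RR_J,\BB)$.

Suppose that $j\geq2$. Now $G_i\in(A_i)^j$ and $G_1+G_2+G_3=\ell^3$. Let $g_i\in\Sym^jA_i\otimes S/(E)$ be the class of $G_i$ in $(E)^j/(E)^{j+1}$. A linear functional $v$ on $E$ defines a derivation $\partial_v$ of $\Sym E\otimes S/(E)$, which kills $\ell^3$. If $v$ vanishes on $A_2$, then
\[
\partial_vg_1=-\partial_vg_3\in\left(\Sym^{j-1}A_1\cap\Sym^{j-1}A_3\right)\otimes S/(E)=0 .
\]
As $A_1\cap A_2=0$, every functional on $A_1$ extends to such a $v$. So all these derivatives of $g_1$ vanish. If $j=2$, we get $g_1=0$ and $G_1\in(E)^3$. If $j=3$, we get $G_1\in Z$.
\end{proof}

Say that $\alpha\in k^s$ has type $(j,t,e)$ over $J$ if
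\[
P_\alpha\in J+Z+(N)+(A)^j
\]
for some $N,A\subseteq S_1$ with $\dim N\leq e$ and $\dim A\leq t$. A subspace of $k^s$ has this type if all its elements do.

\begin{lem}\label{Lem/Step}
Let $J,j,t,e$ be as in Lemma \ref{Lem/Three}, and let $\VV'\subseteq k^s$ be a nonzero subspace. There is a collection of at most $\vert\VV'\vert^{c+1}$ stable ideals $J'\supseteq J$, with $\Phi(J')\leq\Phi(J)+2ct$, such that every subspace $W\subseteq\VV'$ of type $(j,t,e)$ over $J$ has type
\[
(j+1,\ 16t,\ 24e+180t/c)
\]
over some $J'$ in the collection.
\end{lem}

\begin{proof}
For each $\alpha\in\VV'$ of type $(j,t,e)$ over $J$, fix spaces $N_\alpha,A_\alpha$ as in the definition, and a cubic $G_\alpha\in(N_\alpha)+(A_\alpha)^j$ congruent to $P_\alpha$ modulo $J+Z$. If $j=1$, also fix $\BB_\alpha\subseteq S_2$ of dimension at most $t$ with $G_\alpha\in A_\alpha\BB_\alpha$. Otherwise put $\BB_\alpha=0$. These choices do not depend on $W$.

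Given $W$, start with $J^*=J$, and write $\overline{A}_\alpha$ for the image of $A_\alpha$ in $S_1/J^*_1$. As long as some $\alpha'\in W$ satisfies
\[
\EE_{\alpha\in W}\dim(\overline{A}_\alpha\cap\overline{A}_{\alpha'})>t/c,
\]
choose such an $\alpha'$ and replace $J^*$ with $(J^*+(A_{\alpha'}))^{\mathrm{st}}$. Each replacement lowers $\EE_{\alpha\in W}\dim\overline{A}_\alpha$ by more than $t/c$. So the process stops after fewer than $c$ steps, with a stable ideal $J^*$ satisfying $\Phi(J^*)\leq\Phi(J)+ct$.

Let $\alpha_1,\alpha_2$ be independent and uniform in $W$, and put $\alpha_3=-\alpha_1-\alpha_2$. Any two of these three elements are independent and uniform. Hence the sum $\Delta$ of the dimensions of the pairwise intersections of the $\overline{A}_{\alpha_i}$ has mean at most $3t/c$. By Markov's inequality, we can fix $\alpha_2$ so that $\Delta\leq6t/c$ for more than half of the $\alpha_1\in W$. Put
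\[
J'=(J^*+(\BB_{\alpha_2}))^{\mathrm{st}}.
\]
Then $\Phi(J')\leq\Phi(J)+2ct$. By Lemma \ref{Lem/Three} applied to $J^*$, more than half of the elements of $W$ have type $(j+1,8t,12e+90t/c)$ over $J'$. Every element of $W$ is a sum of two of them, which gives the stated type.

Finally, $J'$ is determined by the successive elements $\alpha'$, followed by $\alpha_2$. This is a sequence of at most $c$ elements of $\VV'$, and there are at most $\vert\VV'\vert^{c+1}$ such sequences.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop/CountCub}]
We take $C_2\geq2c$, so that $I$ is stable. Let $t\geq1$. Three applications of Lemma \ref{Lem/Step} change the type of a subspace as follows:
\[
(1,t,0)\ \rightarrow\ \Big(2,\,16t,\,\frac{180t}{c}\Big)\ \rightarrow\ \Big(3,\,256t,\,\frac{7200t}{c}\Big)\ \rightarrow\ \Big(4,\,4096t,\,\frac{218880t}{c}\Big).
\]
The ideal $(A)^4$ contains no nonzero cubic, so the last type implies type $(1,t/2,0)$. These three steps raise $\Phi$ by at most $2c(1+16+256)t=546ct$. They multiply the number of possible ideals by at most $\vert\VV'\vert^{3(c+1)}$.

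Let $W\subseteq\VV'$ be a subspace on which $\srk_IP_\alpha\leq\sigma$. It has type $(1,\sigma,0)$ over $I$. Repeat the three steps for $t=\sigma,\sigma/2,\ldots$ until $t<1$, which takes at most $\log 2\sigma$ rounds. We obtain an ideal $J\supseteq I$ with $\Phi(J)\leq\Phi(I)+1092c\sigma$ and
\[
W\subseteq W_J:=\{\alpha\in\VV'\ \vert\ P_\alpha\in J+Z\}.
\]
As $W$ varies, at most $\vert\VV'\vert^{3(c+1)\log 2\sigma}$ ideals $J$ occur.

It remains to bound $w=\dim W_J$. Let $t_1=\dim J_1$, and let $t_2$ be the codimension in $\RR_J$ of the image of $I_2$. Then $J$ is generated by $I$ and $t_1+t_2$ further elements. The image of $I_2$ has dimension at least $m-t_1/\kappa$, and $\Phi(I)=cm$. Therefore
\[
\Phi(J)-\Phi(I)\geq t_1-ct_1/\kappa+ct_2\geq(t_1+t_2)/2 .
\]
So $t_1+t_2\leq2184c\sigma$. We can absorb the cubes attached to a basis of $W_J$ by adjoining $w$ linear forms to $J$. Property $(\mathrm{S}_\kappa)$ then gives $\kappa w\leq t_1+t_2+w$, whence $w\leq4368c\sigma/\kappa$. The spaces $W_J$ are thus containers with $B=10^4c$ for the rank function $\alpha\mapsto\srk_IP_\alpha$. Lemma \ref{Lem/Count} completes the proof.
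\end{proof}

\subsection{Exponential sums on intersections of quadrics}

We prove Proposition \ref{Prop/Sum} by choosing a representative of $P$ modulo $I$ for which few values of $\beta$ contribute significantly.

\begin{proof}[Proof of Proposition \ref{Prop/Sum}]
The sum equals $q^m\,\EE(\mathbf{1}_{Q=0}\,\psi(P))$, so it depends only on $P$ modulo $I$. Every representative has slice rank at least $\sigma$. By Corollary \ref{Cor/Abs}, it satisfies
\begin{equation}\label{Eq/Term}
\vert\EE\,\psi(P+Q_\beta)\vert\leq q^{-\sigma/40}\qquad\text{for all }\beta .
\end{equation}
This proves the proposition when $\sigma\geq200M$. Assume now that $\sigma<200M$.

We may suppose that $P=\sum_{i=1}^\sigma a_iR_i$, with $a_i\in S_1$ and $R_i\in S_2$. Consider the family
\[
k^\sigma\oplus k^m\rightarrow S_2,\qquad(u,\beta)\mapsto R_u+Q_\beta,\qquad R_u=\sum_iu_iR_i .
\]
Apply Lemma \ref{Lem/Closure} to the span of the $a_i$, with constant $\kappa'=C_1(\log 402M)^2$. We get a space $E$ containing the $a_i$ such that, with $W=W(E)$, the quotient family is $\kappa'$-stable in $S/(E)$ and $\dim E\leq\sigma+\kappa'\dim W$. Let $W_0=W\cap k^m$ and $w_0=\dim W_0$. Since $\dim W\leq\sigma+w_0$, stability of the $Q_\beta$ yields
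\[
\kappa w_0\leq\dim E\leq\sigma+\kappa'(\sigma+w_0).
\]
For $C_3$ large enough, this implies $w_0\leq\sigma/1000$.

Let $W_1$ be the projection of $W$ to $k^\sigma$. Choose a linear map $\tau:k^\sigma\rightarrow k^m$ such that $(u,\tau(u))\in W$ for all $u\in W_1$. Replace $R_u$ with $R_u+Q_{\tau(u)}$. This changes $P$ by an element of $I$, and changes the family by an automorphism of $k^\sigma\oplus k^m$. After this change, $W=W_1\oplus W_0$.

Let $\rho(\beta)$ be the minimum over $u$ of the rank of $R_u+Q_\beta$ in $S/(E)$. The class of $(u,\beta)$ modulo $W$ now determines $\beta$ modulo $W_0$. The quotient family has dimension at most $201M$, so Proposition \ref{Prop/CountQuad} gives
\[
\sharp\{\beta\ \vert\ \rho(\beta)\leq\rho\}\leq q^{(\sigma+\rho)/1000}\qquad\text{for all }\rho\geq0 .
\]
On a translate of the zero set of $E$, the $a_i$ take constant values $u_i$, and $P$ agrees with $R_u$. Hence $\vert\EE\,\psi(P+Q_\beta)\vert\leq q^{-\rho(\beta)/2}$ by \eqref{Eq/Gauss}. We use this bound when $\rho(\beta)>\sigma$, and \eqref{Eq/Term} otherwise:
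\[
\sum_\beta\vert\EE\,\psi(P+Q_\beta)\vert\leq q^{\sigma/500-\sigma/40}+\sum_{\rho>\sigma}q^{\rho/500-\rho/2}\leq2q^{-\sigma/50}.\qedhere
\]
\end{proof}

\subsection{First-order jets}

\begin{proof}[Proof of Lemma \ref{Lem/Jets}]
Let $\widetilde{E}\subseteq\widetilde{S}_1$, and let $E_0,E_1\subseteq S_1$ be its images under the substitutions $\dot x=0$ and $\dot x=x$. If $Q_\beta+\dot Q_{\beta'}\in(\widetilde{E})$, then $Q_\beta\in(E_0)$ and $Q_{\beta+2\beta'}\in(E_1)$. As $p$ is odd, such pairs $(\beta,\beta')$ form a space of dimension at most $2\dim\widetilde{E}/\kappa$. This proves the first assertion.

For the second, split each of the $\rho$ linear forms of a slice decomposition into its parts in $x$ and in $\dot x$. We get $A\subseteq S_1$ with $\dim A\leq2\rho$ and $G+\dot H\in\widetilde{I}+(A,\dot A)$. This ideal is homogeneous in the dotted variables. Separating degrees, we find that $G\in I+(A)$, and that in $S/(A)$
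\[
dH=\sum_iQ_i\,da_i+\sum_ib_i\,dQ_i
\]
for some linear forms $a_i,b_i$. Put $H'=H-\sum_ib_iQ_i$. Then $dH'=\sum_iQ_i\,d(a_i-b_i)$, which we rewrite as
\[
dH'=\sum_{i=1}^tQ_{\beta_i}\,dy_i,
\]
where the $\beta_i\in k^m$ are linearly independent, and so are the $y_i\in S_1/A$.

Complete the $y_i$ to a system of variables of $S/(A)$. For every other variable $z$ we have $\partial H'/\partial z=0$, and therefore $\partial Q_{\beta_i}/\partial z=\partial^2H'/\partial z\,\partial y_i=0$. Thus $Q_{\beta_i}\in(A,y_1,\ldots,y_t)$. Stability gives $\kappa t\leq2\rho+t$, so $t\leq\rho$. Modulo $(A,y_1,\ldots,y_t)$, all partial derivatives of $H'$ vanish, so $H'$ is zero or a cube there. Hence $\srk_IH\leq3\rho+1$.
\end{proof}

This completes the proof of Theorem \ref{Thm/Finite}. We end the section with two examples concerning its hypotheses.

\begin{rmk}\label{Rmk/Skew}
Generators of degree $2$ cannot be omitted from Definition \ref{Def/S}. Take $m=0$ and $s$ odd. Let $z=(z_{ab})$ be a generic skew-symmetric $s\times s$ matrix, and let $R_1,\ldots,R_s$ be quadrics of very large rank in disjoint sets of other variables. Put $P_a=\sum_bz_{ab}R_b$. An ideal generated by linear forms needs at least $w(s-1)/2$ generators to contain $w$ independent combinations of the $P_a$. Yet every zero is singular. Where some $R_a\neq0$, this follows by differentiating $\sum_aR_aP_a=0$. Where all $R_a$ vanish, it follows from $\det z=0$.
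\end{rmk}

\begin{rmk}\label{Rmk/Two}
Theorem \ref{Thm/Finite} is false over $\mathbb{F}_2$. Consider
\[
P_0=x_1^3+\ldots+x_l^3,\qquad P_i=x_i^3+\sum_{j=1}^lu_{ij}v_{ij}(u_{ij}+v_{ij}),\quad1\leq i\leq l .
\]
Over $\overline{\mathbb{F}}_2$, the general member of a $w$-dimensional space of combinations has singular locus of codimension at least $lw$. For a cubic in an ideal with $t$ generators of lower degree, this codimension is at most $2t$. So property $(\mathrm{S}_{l/2})$ holds. But every zero over $\mathbb{F}_2$ has $x=0$ and is singular. Treating all $2$-adic fields therefore requires a further idea.
\end{rmk}

\section{Applications to forms over $p$-adic fields}\label{Sect/Padic}

\subsection{Minimal models}

Let $F_1,\ldots,F_r$ and $\nu$ be as in Theorem \ref{Thm/Count}, and let $k=\OO/\varpi$. Choose an integer $\kappa\geq1$ such that
\begin{equation}\label{Eq/Kappa}
\kappa\geq C_0\big(\log(2(\kappa+2)r)\big)^2 .
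\end{equation}
We can take $\kappa$ at most an absolute constant times $(\log 2r)^2$. For $d=1,2,3$, let $\FF_d$ be the $\OO$-span of those forms $\varpi^{-\nu}F_i$ which have degree $d$.

\begin{df}
A model is a pair of $\OO$-lattices $L_1\subset K[x]_1$ and $L_2\subset K[x]_2$ such that
\[
L_1\supseteq\OO[x]_1+\FF_1,\qquad L_2\supseteq L_1^2+\FF_2 .
\]
Given a model, put $L_3=L_1L_2+\FF_3$ and
\[
\lambda_1=\length(L_1/\OO[x]_1),\qquad\lambda_2=\length(L_2/L_1^2),\qquad\lambda_3=\length(L_3/L_1L_2).
\]
The cost of the model is $\lambda_1+\kappa\lambda_2+\kappa^2\lambda_3$. A model of least cost is called minimal.
\end{df}

Costs are nonnegative integers, so a minimal model exists; fix one. The model in which both inclusions are equalities has cost at most $\kappa^2r\nu$. Hence our minimal model satisfies
\begin{equation}\label{Eq/Cost}
\lambda_1+\lambda_2+\lambda_3\leq\kappa^2r\nu .
\end{equation}

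We now attach equations to this model. Choose a basis $y_1,\ldots,y_n$ of $L_1$, so that $L_1^2=\OO[y]_2$. Write
\[
L_2/L_1^2=\bigoplus_{i=1}^m(\OO/\varpi^{a_i})\,\eta_i,\qquad L_3/L_1L_2=\bigoplus_{j=1}^s(\OO/\varpi^{b_j})\,\varphi_j,
\]
with $\eta_i\in L_2$, $\varphi_j\in L_3$ and $a_i,b_j\geq1$. Introduce variables $h_1,\ldots,h_m$ of degree $2$. The substitution $h=\eta$ maps $\OO[y,h]_2$ onto $L_2$ and $\OO[y,h]_3$ onto $L_1L_2$. So there are $Q_i\in\OO[y]_2$ and $P_j\in\OO[y,h]_3$ such that
\[
\varpi^{a_i}\eta_i=Q_i(y),\qquad\varpi^{b_j}\varphi_j=P_j(y,\eta).
\]
Denote by $\overline{Q}_i,\overline{P}_j$ their reductions in $S=k[y,h]$.

\begin{prop}\label{Prop/Minimal}
The system $(\overline{Q},\overline{P})$ has property $(\mathrm{S}_\kappa)$. Moreover, $s\leq r$ and $m\leq(\kappa+1)r$.
\end{prop}

\begin{proof}
We compare $(L_1,L_2)$ with other models, whose data we mark with primes. Note that $\lambda_3$ is the length of $\FF_3/(\FF_3\cap L_1L_2)$, so it does not increase when $L_1$ and $L_2$ are enlarged. Note also that the $\varpi^{-1}Q_i(y)$ form a $k$-basis of the $\varpi$-torsion of $L_2/L_1^2$. Likewise, the $\varpi^{-1}P_j(y,\eta)$ form a $k$-basis of the $\varpi$-torsion of $L_3/L_1L_2$.

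Suppose that $\overline{Q}_\beta\in(\overline{g}_1,\ldots,\overline{g}_t)$ for all $\beta$ in a space of dimension $w$, where $g_i\in L_1$. Put
\[
L_1'=L_1+\sum_i\OO\,\varpi^{-1}g_i,\qquad L_2'=L_2+(L_1')^2 .
\]
For any lift of such a $\beta$ to $\OO^m$, we have $\varpi^{-1}Q_\beta\in(L_1')^2$. So the surjection $L_2/L_1^2\rightarrow L_2'/(L_1')^2$ has kernel of length at least $w$. The cost changes by at most $t-\kappa w$, and minimality gives $w\leq t/\kappa$.

Next, suppose that $\overline{P}_\alpha\in(\overline{Q}_1,\ldots,\overline{Q}_m,\overline{g}_1,\ldots,\overline{g}_t)$ for all $\alpha$ in a space of dimension $w$, where the $g_i\in\OO[y,h]$ have degrees $1$ or $2$. Put
\[
L_1'=L_1+\sum_{\deg g_i=1}\OO\,\varpi^{-1}g_i,\qquad L_2'=L_2+(L_1')^2+\sum_{\deg g_i=2}\OO\,\varpi^{-1}g_i(y,\eta).
\]
Then $\lambda_1+\kappa\lambda_2$ increases by at most $\kappa t$. For any lift of such an $\alpha$, we can write
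\[
P_\alpha=\sum_i\ell_iQ_i+\sum_ig_ig_i'+\varpi G
\]
with homogeneous $\ell_i,g_i',G\in\OO[y,h]$. Substitute $h=\eta$ and divide by $\varpi$. Since $\varpi^{-1}Q_i\in L_2$, we get $\varpi^{-1}P_\alpha(y,\eta)\in L_1'L_2'$. Hence $\lambda_3'\leq\lambda_3-w$. Minimality gives $\kappa t\geq\kappa^2w$, which establishes property $(\mathrm{S}_\kappa)$.

The module $L_3/L_1L_2$ is a quotient of $\FF_3$, so $s\leq r$. To bound $m$, we shrink the model, setting
\[
L_1'=L_1,\qquad L_2'=L_1^2+\varpi L_2+\FF_2 .
\]
The $k$-vector space $L_2/L_2'$ has dimension at least $m-r$, so $\lambda_2'\leq\lambda_2-m+r$. On the other hand, $\FF_3\cap L_1L_2'$ contains $\varpi(\FF_3\cap L_1L_2)$, and $\FF_3$ has rank at most $r$. So $\lambda_3'\leq\lambda_3+r$. Minimality now gives $\kappa(m-r)\leq\kappa^2r$.
\end{proof}

\subsection{Counts of solutions and $p$-adic zeros}

Volumes are taken for the Haar measures giving mass $1$ to integral points in the indicated coordinates.

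\begin{proof}[Proof of Theorem \ref{Thm/Count}]
Let $\Omega\subset K^n$ be the set of points at which all $y_i$, $\eta_i$ and $\varphi_j$ take values in $\OO$. Every element of $L_1$, $L_2$ and $L_3$ is integral on $\Omega$. So every $x\in\Omega$ lies in $\OO^n$ and satisfies $F_i(x)\equiv0\pmod{\varpi^\nu}$ for all $i$. We bound the volume of $\Omega$ from below.

Consider the polynomial map
\[
\Psi:\OO^{n+m}\rightarrow\OO^{m+s},\qquad(y,h)\mapsto\big((Q_i(y)-\varpi^{a_i}h_i)_i,\ (P_j(y,h))_j\big).
\]
Its reduction is $(\overline{Q},\overline{P})$. By Proposition \ref{Prop/Minimal} and \eqref{Eq/Kappa}, Theorem \ref{Thm/Finite} applies with $M=(\kappa+2)r$. So the residue classes of nonsingular zeros have total volume at least $\frac12q^{-m-s}$. By Hensel's lemma, $\Psi$ sends the uniform probability measure on each such class to the uniform probability measure on $(\varpi\OO)^{m+s}$.

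Fix an integer $b\geq0$ with $b\geq b_j$ for all $j$. Since $\sum_ia_i=\lambda_2$ and $\sum_jb_j=\lambda_3$, the set of $(y,h)\in\OO^{n+m}$ satisfying
\[
Q_i(y)\equiv\varpi^{a_i}h_i\pmod{\varpi^{a_i+b}},\qquad P_j(y,h)\equiv0\pmod{\varpi^{b_j}}
\]
for all $i,j$ has volume at least $\frac12q^{-\lambda_2-\lambda_3-mb}$. At such a point, $\eta(y)$ is integral and congruent to $h$ modulo $\varpi^b$. Hence $P_j(y,\eta(y))\equiv0\pmod{\varpi^{b_j}}$, and $y$ defines a point of $\Omega$. For fixed $y$, the possible $h$ have volume at most $q^{-mb}$. So $\Omega$ has volume at least $\frac12q^{-\lambda_2-\lambda_3}$ in the coordinates $y$.

Returning to the coordinates $x$ multiplies volumes by $q^{-\lambda_1}$. By \eqref{Eq/Cost}, the proportion of solutions in $(\OO/\varpi^\nu)^n$ is at least
\[
\tfrac12\,q^{-\lambda_1-\lambda_2-\lambda_3}\geq q^{-(\kappa^2+1)r\nu}.
\]
As $\kappa^2+1\leq C'(\log 2r)^4$ for an absolute constant $C'$, the theorem follows.
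\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm/Zeros}]
Scale the forms so that their coefficients lie in $\OO$, and suppose that they have no common nontrivial zero. By compactness, there is an integer $a\geq1$ such that no primitive vector of $\OO^n$ is a common zero modulo $\varpi^a$. Since the degrees are at most $3$, every common zero modulo $\varpi^{3l+a}$ lies in $\varpi^l\OO^n$, for all $l\geq1$. Theorem \ref{Thm/Count} then gives
\[
nl\leq(3l+a)\,C'r(\log 2r)^4 .
\]
Letting $l$ tend to infinity, we find $n\leq3C'r(\log 2r)^4$. So the theorem holds with $C=3C'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor/Linear}]
We argue by induction on $m$, the case $m=0$ being trivial. Suppose that the cubics $F_i$ vanish on the span of independent vectors $v_1,\ldots,v_{m-1}$. We look for a nonzero vector $v$, in a fixed complement of this span, such that $F_i(v+\sum_jt_jv_j)$ vanishes identically in $t$ for all $i$. This imposes $r$ cubic, $r(m-1)$ quadratic and $r\binom m2$ linear equations on $v$. After solving the linear equations, we are left with $rm$ forms in at least
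\[
n-m+1-r\binom m2>Crm(\log 2rm)^4
\]
variables. Theorem \ref{Thm/Zeros} provides $v$, and by homogeneity the $F_i$ vanish on the span of $v_1,\ldots,v_{m-1},v$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AKZ21} K.~Adiprasito, D.~Kazhdan and T.~Ziegler. On the Schmidt and analytic ranks for trilinear forms. arXiv preprint, 2021.

\bibitem{AA18} A.~Aizenbud and N.~Avni. Counting points of schemes over finite rings and counting representations of arithmetic lattices. \emph{Duke Math. J.} 167, 2018.

\bibitem{AH20} T.~Ananyan and M.~Hochster. Small subalgebras of polynomial rings and Stillman's conjecture. \emph{J. Amer. Math. Soc.} 33, 2020.

\bibitem{AK65} J.~Ax and S.~Kochen. Diophantine problems over local fields I. \emph{Amer. J. Math.} 87, 1965.

\bibitem{BMS15} J.~Balogh, R.~Morris and W.~Samotij. Independent sets in hypergraphs. \emph{J. Amer. Math. Soc.} 28, 2015.

\bibitem{BLM62} B.~J.~Birch, D.~J.~Lewis and T.~G.~Murphy. Simultaneous quadratic forms. \emph{Amer. J. Math.} 84, 1962.

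\bibitem{Bra45} R.~Brauer. A note on systems of homogeneous algebraic equations. \emph{Bull. Amer. Math. Soc.} 51, 1945.

\bibitem{CM22} A.~Cohen and G.~Moshkovitz. Structure vs.\ randomness for bilinear maps. \emph{Discrete Analysis}, 2022.

\bibitem{Dem50} V.~B.~Demyanov. On cubic forms in discretely normed fields. \emph{Dokl. Akad. Nauk SSSR} 74, 1950.

\bibitem{Fla62} H.~Flanders. On spaces of linear transformations with bounded rank. \emph{J. London Math. Soc.} 37, 1962.

\bibitem{HB10} D.~R.~Heath-Brown. Zeros of systems of $p$-adic quadratic forms. \emph{Compos. Math.} 146, 2010.

\bibitem{Kar23} T.~Karam. Small sunflowers and the structure of slice rank decompositions. arXiv preprint, 2023.

\bibitem{KP23} D.~Kazhdan and A.~Polishchuk. Linear subspaces of minimal codimension in hypersurfaces. \emph{Math. Res. Lett.} 30, 2023.

\bibitem{KW82} D.~J.~Kleitman and K.~J.~Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.} 41, 1982.

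\bibitem{LZ24} A.~Lampert and T.~Ziegler. Relative rank and regularization. \emph{Forum Math. Sigma} 12, 2024.

\bibitem{LS83} D.~B.~Leep and W.~M.~Schmidt. Systems of homogeneous equations. \emph{Invent. Math.} 71, 1983.

\bibitem{Lew52} D.~J.~Lewis. Cubic homogeneous polynomials over $p$-adic number fields. \emph{Ann. of Math.} 56, 1952.

\bibitem{LPW88} L.~Low, J.~Pitman and A.~Wolff. Simultaneous diagonal congruences. \emph{J. Number Theory} 29, 1988.

\bibitem{Mus01} M.~Musta\c{t}\u{a}. Jet schemes of locally complete intersection canonical singularities. \emph{Invent. Math.} 145, 2001.

\bibitem{RS24} O.~Regev and N.~Stephens-Davidowitz. A reverse Minkowski theorem. \emph{Ann. of Math.} 199, 2024.

\bibitem{ST15} D.~Saxton and A.~Thomason. Hypergraph containers. \emph{Invent. Math.} 201, 2015.

\bibitem{Sch82} W.~M.~Schmidt. On cubic polynomials III. Systems of $p$-adic equations. \emph{Monatsh. Math.} 93, 1982.

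\bibitem{Ter66} G.~Terjanian. Un contre-exemple \`a une conjecture d'Artin. \emph{C. R. Acad. Sci. Paris} 262, 1966.

\bibitem{War35} E.~Warning. Bemerkung zur vorstehenden Arbeit von Herrn Chevalley. \emph{Abh. Math. Sem. Univ. Hamburg} 11, 1935.

\bibitem{Woo98} T.~D.~Wooley. On the local solubility of Diophantine systems. \emph{Compos. Math.} 111, 1998.

\end{thebibliography}

\end{document}
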